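# Twisted characters for automorphisms of infinite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the characters of a split reductive group $G$ over $F=\mathbb F_q((t))$, twisted by $\theta=\theta_0\sigma$. Here $\theta_0$ is an algebraic automorphism and $\sigma$ is a wild automorphism of $F$, in general of infinite order. Wintenberger attached to $\sigma$ a local field $E$. We show that $E$ governs the local integrability of the twisted characters. For $G=\mathrm{GL}(n,F)$, $n\ge2$, and $\theta=\sigma$, they are all locally integrable if $E\ne\mathbb Q_p$. If $E=\mathbb Q_p$, the twisted character of every invariant irreducible tempered representation is a measure with a nonzero singular part. This happens for $\sigma(t)=t+t^2$ over $\mathbb F_p$, $p$ odd. The same dichotomy holds, in every nonabelian $G$, for the representation induced from the trivial character of a Borel subgroup. For arbitrary $G$, $\theta_0$ and representations, we prove local integrability by a purely local method, unless $E$ is a $p$-adic field of degree at most one more than the semisimple rank.

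*Keywords:* twisted characters, local integrability, fields of norms, Bruhat–Tits buildings.

## Introduction

The character of an admissible representation $\pi$ of a reductive group $G$ over a local field is defined as a distribution, $f\mapsto\operatorname{tr}\pi(f)$. Harish-Chandra [H] proved that over a $p$-adic field it is given by a locally integrable function.

If $\pi$ is invariant under an automorphism $\theta$ of $G$, it also has a twisted character $\chi_\pi$, a distribution on the coset $G\theta$. Clozel [C] extended Harish-Chandra's theorem to $\theta$ of finite order. Liftings are expressed by identities between values of such characters. Examples are base change [AC] and the identity of Flicker and Zinoviev [FZ] for a small representation of $\mathrm{PGL}(4)$. Local integrability is what turns an identity between values into one between traces.

In positive characteristic, integrability of ordinary characters was proved for $\mathrm{GL}(n)$ by Lemaire [L] (see also [AAGKS]). It was proved for large $p$ by Cluckers, Gordon and Halupczok [CGH], and under explicit hypotheses by Tsai [Ts]. Twisted characters for algebraic automorphisms are treated in [L′].

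Over $F=\mathbb F_q((t))$ there are many more automorphisms. The *wild* automorphisms $\sigma:t\mapsto t+a_1t^2+a_2t^3+\cdots$ form a subgroup of finite index in $\operatorname{Aut}F$, and they typically have infinite order. By a theorem of Wintenberger [W], such a $\sigma$ of infinite order comes from a totally ramified $\mathbb Z_p$-extension of a local field $E$. Put
$$d=[E:\mathbb Q_p]$$
if $E$ has characteristic zero. Put $d=\infty$ if $E$ has characteristic $p$, or if $\sigma$ has finite order.

*Our aim is to determine when the characters of a split group over $F$, twisted by $\theta=\theta_0\sigma$ with $\theta_0$ algebraic, are locally integrable.*

*We prove that for $\mathrm{GL}(n)$, $n\geq2$, and $\theta=\sigma$, all twisted characters are locally integrable if and only if $d\ne1$* (Theorem III). When $d=1$ integrability fails for every invariant irreducible tempered representation, for example for the supercuspidal ones of depth zero.

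The exceptional case is common. For odd $p$, the series with $a_1\ne0$ and $a_2\ne a_1^2$ are minimally ramified [LR]. This means that $E$ is the unramified extension of $\mathbb Q_p$ with residue field $\mathbb F_q$. So for $\sigma(t)=t+t^2$ the analogue of Harish-Chandra's theorem is false for $\mathrm{GL}(n,\mathbb F_p((t)))$ and true for $\mathrm{GL}(n,\mathbb F_{p^2}((t)))$. The reason is that the units of $E$ which are norms from every layer of the $\mathbb Z_p$-extension form a finite group precisely when $E=\mathbb Q_p$.

*We show that the same dichotomy holds in every nonabelian split group for the representation induced from the trivial character of a Borel subgroup* (Theorem I). *For every split group of semisimple rank $\ell$, every $\theta_0$ and every representation of finite length, we prove local integrability when $d\ge\ell+2$* (Theorem II). There is no restriction on $p$, and the case $\sigma=1$ is included.

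The proofs of Theorems I and II are purely local. We start from the resolutions of Schneider and Stuhler [SS], in the form given by Meyer and Solleveld [MS]. The latter asked in [MS′] whether these could yield integrability. We rearrange the resulting character formula so that each term has vanishing averages over a unipotent group, like the cusp forms in Harish-Chandra's treatment of supercuspidal characters. Such a term survives only where a semilinear operator nearly has a fixed vector, and we bound the measure of that set in terms of $d$.

Theorem III also uses base change and close local fields. They serve to dominate every twisted character by those of the small representations of Theorem I.

For general representations the range $2\le d\le\ell+1$ remains open outside the case of Theorem III. We expect integrability there too.

## Norm map

Let $R=\mathbb F_q[[t]]$. Fix a wild automorphism $\sigma$, and put $\eta=\sigma(t)/t\in1+tR$. Let $\Gamma$ be the closed group generated by $\sigma$.

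If $\Gamma$ is finite, put $E=F^\sigma$ and $\mathcal N=N_{F/E}$. Otherwise, by [W] (see also [Ke]), $F$ is the field of norms of a totally ramified extension $E_\infty=\bigcup E_m$ of a local field $E=E_0$. Its Galois group is $\Gamma\simeq\mathbb Z_p$, and $[E_m:E]=p^m$. Write $R_m$ for the ring of integers of $E_m$, and $\mathfrak p_m$ for its maximal ideal. We use the following facts from [W′].

1. $F^\times=\varprojlim E_m^\times$ under the norm maps. We write $x^{(m)}$ for the components of $x$, with $0^{(m)}=0$, and put $\mathcal Nx=x^{(0)}$.
2. The map $x\mapsto x^{(m)}$ induces $\sigma$-equivariant ring isomorphisms $R/t^{r_m}R\simeq R_m/\mathfrak p_m^{r_m}$, where $r_m\to\infty$.
3. The finite separable extensions of $F$ are the fields of norms $F_L$ of the fields $LE_\infty$, for $L/E$ finite separable. This identifies the absolute Galois groups of $F$ and $E_\infty$.

In all cases $\mathcal N:F^\times\to E^\times$ is continuous, and $\mathcal N(\sigma(y)/y)=1$. When $d=\infty$, an estimate containing $d$ is asserted for every finite value of $d$, with a constant depending on that value.

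**1. Proposition.** *(a) For $a,j\ge1$, let $\nu_a(j)$ be the order of the image of $\mathcal N(R^\times)^a$ in $E^\times/\mathcal N(1+t^jR)$. Then $\nu_a(j)\ge c\,j^{d-1}$, with $c>0$ independent of $j$.*

*(b) If $d=1$, the kernel of $\mathcal N$ is open in $R^\times$. It consists of the elements $\eta^c\sigma(w)/w$ with $c\in\mathbb Z_p$ and $w\in R^\times$.*

*Proof.* (a) Let $U\supset U^1\supset U^2\supset\cdots$ be the filtration of the units of $E$. By class field theory, $\mathcal N(R^\times)$ is the kernel of the reciprocity surjection $U\to\Gamma$. Let $I(i)$ be the index in $\Gamma$ of the image of $U^i$. The Herbrand function is $\psi(i)=I(1)+\dots+I(i)$, and $\mathcal N(1+t^{\psi(i)}R)\subset U^i$ ([S], V.6 and XV.2). Hence
$$\nu_a(j)\ge\#(U/U^i)^a/I(i)\qquad\text{if }j\ge\psi(i).$$

Suppose that $E$ is $p$-adic, with absolute ramification index $e$. Then $U^{i+e}=(U^i)^p$ for large $i$, so $I(i)$ and $\psi(i)$ are $O(p^{i/e})$. The $a$-th powers have finite index in $U$, so $\#(U/U^i)^a\ge c'q^i=c'p^{di/e}$. This gives the bound.

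In characteristic $p$ we have $(U^i)^p\subset U^{pi}$. Thus $I(i)\le pi$ and $\psi(i)\le pi^2$, while $\#(U/U^i)^a\ge q^{i/a-1}$. So $\nu_a(j)$ grows faster than any power of $j$.

(b) The kernel of a surjection $\mathbb Z_p^\times\to\mathbb Z_p$ is finite, so $\ker\mathcal N$ is open. Let $\mathcal Nu=1$. Hilbert's Theorem 90 for $E_m/E$ and fact 2 show that $u$ has the required form modulo $t^{r_m}$, for every $m$. The set of elements of that form is compact, so it contains $u$. ∎

## Eigenvalues

Let $\Phi$ be a $\sigma$-semilinear bijection of $F^n$. Denote the maximum norm by $\|\cdot\|$. An additive map $L$ is *bounded below* if $\|LX\|\ge c\|X\|$ for all $X$, with $c>0$. Compact groups carry their Haar measure of mass one.

**2. Proposition.** *Let $a\ge1$.*

*(a) If $d\ge2$, then $1-u^{-a}\Phi$ is bounded below for almost all $u\in R^\times$.*

*(b) Let $\Lambda$ be a lattice with $\Phi\Lambda=\Lambda$, and let $s\ge1$. The set of $u\in R^\times$ with $(1-u^{-a}\Phi)\Lambda\not\supset t^s\Lambda$ has measure at most $Cs^{1-d}$. The constant $C$ is independent of $\Phi$, $\Lambda$ and $s$.*

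*Proof.* (a) Suppose that $\|(1-u^{-a}\Phi)X_i\|/\|X_i\|\to0$. Write $X_i=t^{c_i}Y_i$ with $\|Y_i\|=1$. Along a subsequence, $Y_i\to Y$ and $c_i\to c\in\mathbb Z_p$. Then $\Phi Y=u^a\eta^{-c}Y$.

The norm of the eigenvalue on a $\Phi$-stable line depends only on the isomorphism class of that line with its operator. By the Jordan–Hölder theorem, $\mathcal N(u)^a$ therefore has at most $n$ possible values. The group $\mathcal N(R^\times)^a$ is infinite by Proposition 1, so these $u$ form a null set.

(b) Put $w=\lfloor s/2^n\rfloor$. We may assume that $w\ge1$. The characters of $F^n$ form an $F$-vector space, on which $\Psi\xi=\xi\circ\Phi^{-1}$ is $\sigma$-semilinear. The annihilator of $\Lambda$ is a $\Psi$-stable lattice, which we identify with $R^n$.

For $u$ as in the statement there is a character $\xi$ which is trivial on $(1-u^{-a}\Phi)\Lambda$ but not on $t^s\Lambda$. So $\Psi\xi\equiv u^{-a}\xi$ modulo $R^n$, and $\xi=t^{-j}v$ with $\|v\|=1$ and $j>s$. Hence
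$$\Psi v\equiv\eta^ju^{-a}v\pmod{t^s}.$$

Let $S$ be the set of all $v$ with $\|v\|=1$ and $\Psi v\equiv c_vv\pmod{t^s}$ for some unit $c_v$. We claim that the $\mathcal N(c_v)$ lie in at most $n$ cosets of $\mathcal N(1+t^wR)$. The measure to be bounded is then at most $n/\nu_a(w)$, and Proposition 1 applies.

Let $\delta_k$ be the least valuation of a $k\times k$ minor formed from $k$ vectors of $S$. Thus $\delta_1=0$ and $\delta_{n+1}=\infty$. Take the largest $k$ with $\delta_k\le(2^{k-1}-1)w$. Then
$$\delta_{k+1}>2\delta_k+w,\qquad s\ge\delta_k+w.$$
Choose $v_1,\dots,v_k\in S$ and $k$ coordinates giving a minor of valuation $\delta_k$.

For $v\in S$ write $v=\sum y_iv_i+z$, where $z$ vanishes in the chosen coordinates. Cramer's rule and the minimality of $\delta_k$ give $y_i\in R$. The minors with one more coordinate show that $z$ has valuation at least $\delta_{k+1}-\delta_k>\delta_k+w$. In particular some $y_i$ is a unit. Applying $\Psi-c_v$ gives
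$$\sum_i\bigl(\sigma(y_i)c_{v_i}-y_ic_v\bigr)v_i\equiv0\pmod{t^{\delta_k+w}}.$$
By Cramer's rule each coefficient is divisible by $t^w$. For a unit $y_i$ this says that $c_v\equiv c_{v_i}\sigma(y_i)/y_i$ modulo $t^w$, which proves the claim. ∎

## Characters

Let $\mathbf G$ be a split connected reductive group over $\mathbb F_p$, with split maximal torus $\mathbf T$. Put $G=\mathbf G(F)$. Let $\theta_0$ be an $F$-automorphism of $\mathbf G$, and let $\theta=\theta_0\sigma$. We regard $\tilde G=G\theta$ as a coset in $G\rtimes\mathbb Z$, with the Haar measure of $G$.

Let $(\pi,V)$ be a complex representation of $G\rtimes\mathbb Z$ whose restriction to $G$ is smooth and of finite length. Its *twisted character* is the distribution
$$\chi_\pi(f)=\operatorname{tr}\int_{\tilde G}f(\gamma)\pi(\gamma)\,d\gamma,\qquad f\in C_c^\infty(\tilde G).$$
Only the $\theta$-invariant irreducible constituents contribute to it.

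The group $G\rtimes\mathbb Z$ acts on the reduced building $\mathcal B$. Let $\mathcal A$ be the apartment of $\mathbf T$. For $x\in\mathcal A$ and $s\ge0$, let $G_{x,s}$ be the Moy–Prasad group. It contains the root element $u_\alpha(c)$ exactly when $\operatorname{val}(c)+\alpha(x)\ge s$. Put $G_x=G_{x,0}$. For a compact group $J$, let $e_J$ denote its Haar measure.

The next proposition adapts an argument of Casselman [Ca].

**3. Proposition.** *Suppose that $\gamma\in\tilde G$ fixes no point of $\mathcal B$. Then $\gamma$ normalizes a proper parabolic subgroup $M\bar N$ and its Levi factor $M$, with the following property. If the twisted character of the Jacquet module $V_{\bar N}$ is locally integrable on $M\gamma$, then $\chi_\pi$ is integrable near $\gamma$.*

*Proof.* The isometry $\gamma$ has an axis ([BH], II.6), which after conjugation lies in $\mathcal A$. Take $o$ on the axis and write $\gamma o=o+\lambda$. Let $N,M,\bar N$ correspond to the roots which are positive, zero and negative on $\lambda$. Since $\gamma$ fixes both ends of the axis, it normalizes these three groups.

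For $j\ge1$ the group $J=J^j=G_{o,j}$ has an Iwahori factorization $J_{\bar N}J_MJ_N$. Every $a\in J^1_M\gamma$ satisfies $aJa^{-1}=G_{o+\lambda,j}$. So $a$ normalizes $J_M$, and the groups $a^kJ_{\bar N}a^{-k}$ and $a^{-k}J_Na^k$ decrease to $\{1\}$.

On $V^J$ the $k$-th power of $\pi(e_Ja)$ is therefore $\pi(e_{J_{\bar N}}a^k)$. The surjection $V^J\to(V_{\bar N})^{J_M}$ intertwines $\pi(e_Ja)$ with $a$, and $\pi(e_Ja)$ is nilpotent on its kernel. Put $D_j(g)=\operatorname{tr}\pi(g\,e_{J^j})$ for $g\in\tilde G$. We have shown that
$$D_j(a)=\operatorname{tr}\bigl(a\mid(V_{\bar N})^{J^j_M}\bigr)\qquad(a\in J^1_M\gamma).$$
By hypothesis these functions converge in $L^1(J^1_M\gamma)$.

Now take $J=J^1$, and put $J_{k,l}=(\gamma^lJ_{\bar N}\gamma^{-l})J_M(\gamma^{-k}J_N\gamma^k)$. This is a group, and its three factors may be taken in any order. Let $\phi$ be a continuous function on $\tilde G$, invariant under conjugation by $J$. Moving one factor past $\gamma$ and permuting cyclically shows that the mean of $\phi$ over $J_{k,l}\gamma$ is unchanged when $k$ or $l$ increases by one. In the limit, the means of $\phi$ over $J\gamma$ and over $J_M\gamma$ are equal.

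Apply this to $\phi=|D_j-D_{j'}|$. It follows that $D_j$ converges in $L^1(J\gamma)$. Its limit as a distribution is $\chi_\pi$. ∎

## Small representations

In this section $\theta_0$ is defined over $\mathbb F_p$ and preserves a pinning, with Borel subgroup $B$. Put $K=\mathbf G(R)$. Let $P=MN$ be a $\theta$-stable standard parabolic subgroup, and let $I_P(1)$ be normalizedly induced from its trivial representation. Let $\theta$ act on it by $\varphi\mapsto\varphi\circ\theta^{-1}$.

The operators on $I_P(1)$ are given by kernels on $K\times K$. Integrating over the diagonal shows that the twisted character is the positive measure
$$\mu_P(f)=\int_K\int_Pf(k\,g\theta\,k^{-1})\,\delta_P(g)^{1/2}\,dg\,dk,$$
where $dg$ is a left Haar measure on $P$.

**I. Theorem.** *(a) If $d\ge2$, then $\mu_P$ is given by a locally integrable function.*

*(b) If $d=1$ and $\theta_0$ fixes a simple root, then $\mu_B$ gives positive mass to a set of Haar measure zero.*

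*Proof.* (a) Call $g\in P$ *regular* if $1-\operatorname{Ad}(g\theta)$ is bounded below on $\mathfrak g/\mathfrak p$. This condition is open, and invariant under $\theta$-conjugation by $P$.

Choose a $\theta$-fixed cocharacter $\lambda$ defining $P$. Its weights filter $\mathfrak g/\mathfrak p$, and $g$ is regular if the operator is bounded below on each graded piece. Replacing $g$ by $\lambda(u)g$ multiplies $\operatorname{Ad}(g\theta)$ by $u^{-a}$ on the piece of weight $-a$. By Proposition 2(a) and Fubini's theorem, almost every $g$ is regular.

Consider the map $(\bar n,g)\mapsto\bar n\,g\,\theta(\bar n)^{-1}$ from $\bar N\times P$ to $G$, near $(1,g_0)$ with $g_0$ regular. In coordinates it is an analytic function of the variables and of their images under the additive isometry $\sigma$. So the difference of its values at $z$ and $z'$ is $L(z-z')+o(\|z-z'\|)$, where
$$L(X,Y)=X+Y-\operatorname{Ad}(g_0\theta)X\qquad(X\in\bar{\mathfrak n},\ Y\in\mathfrak p).$$
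The map $L$ is bounded below. Hence, locally, the inverse image of a ball of radius $\rho$ lies in a ball of radius $C\rho$. Source and target have the same dimension, so locally the image of Haar measure has bounded density.

The group $K$ is covered by finitely many translates of $\bar N_0\mathbf P(R)$, with $\bar N_0\subset\bar N$ open and as small as we wish. Thus the part of $\mu_P$ coming from a compact set of regular $g$ is absolutely continuous. These parts increase to $\mu_P$.

(b) Normalize the measures so that $K\theta$ has mass one. Let $K_j$ be the principal congruence subgroup of level $j$. For $\gamma\in K\theta$, the ratio
$$X_j(\gamma)=\mu_B(K_j\gamma)/\operatorname{vol}(K_j)$$
is the number of fixed points of $\gamma$ on $(\mathbf G/\mathbf B)(R/t^j)$. The set where $\sup_jX_j>C$ is a disjoint union of cosets on which this ratio exceeds $C$. Its volume is thus at most $1/C$. So the $K$-invariant set where $\sup_jX_j=\infty$ is null.

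Let $\alpha$ be a simple root fixed by $\theta_0$. Let $b\in\mathbf B(R)$ be such that $u=\alpha(b)^{-1}$ lies in $\ker\mathcal N$. By Proposition 1(b) these $b$ have positive measure. It suffices to show that $\sup_jX_j(b\theta)=\infty$.

On the projective line in $\mathbf G/\mathbf B$ attached to $\alpha$, the element $b\theta$ acts by
$$x\mapsto u\sigma(x)/(1+b'\sigma(x)),\qquad\text{with }b'\in R.$$
If $2\operatorname{val}(x)\ge j$, then $x$ is fixed modulo $t^j$ as soon as $u\sigma(x)\equiv x$.

Write $u=\eta^c\sigma(w)/w$. Given $h$, choose $j\ge2p^h$ with $j+c\in p^h\mathbb Z_p$. For $0\le i\le h$ put $x_i=t^{j-p^i}/w$. Then
$$u\sigma(x_i)/x_i=\eta^{c+j-p^i}\equiv1\pmod{t^{p^i}},$$
because the exponent is divisible by $p^i$ and $F$ has characteristic $p$. So $x_0,\dots,x_h$ are distinct fixed points modulo $t^j$. As $h$ is arbitrary, (b) is proved. ∎

*Remark.* The condition on $\theta_0$ in (b) holds for the identity in any nonabelian group. It also holds for the pinned form of the transpose-inverse automorphism of $\mathrm{PGL}(4)$ studied in [FZ].

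## Integrability for general groups

Now $\theta_0$ and $\pi$ are arbitrary. Let $\ell=\dim\mathcal B$.

**II. Theorem.** *If $d\ge\ell+2$, then $\chi_\pi$ is given by a locally integrable function on $\tilde G$.*

The hypothesis passes to Levi subgroups. By Proposition 3 and induction on $\ell$, we need only work near an element $\gamma_0$ which fixes a point $o$. We may take $o\in\mathcal A$. In this section $K$ denotes $G_o$.

Replace $\theta$ by an element of $K\gamma_0$ which stabilizes $\mathcal A$ and an alcove of $\mathcal A$ whose closure contains $o$. The closed cone $\mathcal C$ spanned at $o$ by this alcove is $\theta$-stable. It meets each $K$-orbit in $\mathcal B$ exactly once. We shall prove integrability on $K\theta=K\gamma_0$.

Choose an integer $r\ge1$ such that the spaces $V_x=V^{G_{x,r+}}$, for $x\in\mathcal B$, span $V$. The space $V_x$ depends only on the facet of $x$. We use the following theorem of [MS].

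> For a finite convex subcomplex $\Sigma\subset\mathcal B$, the complex of oriented chains of $\Sigma$ with coefficients in the $V_x$ is a resolution of $V_\Sigma=\sum_{x\in\Sigma}V_x$.

We let $\Sigma$ run over the smallest convex subcomplexes containing the balls around $o$. They are finite, are stable under $K$ and $\theta$, and exhaust $\mathcal B$. Each operator $\pi(f)$ has finite rank. Hence, as distributions on $K\theta$,
$$\chi_\pi=\lim_\Sigma\operatorname{tr}(\,\cdot\mid V_\Sigma).\tag{1}$$

For $x\in\mathcal C^\theta$ put $K_x=K\cap G_x$. Let $W$ be a subspace of $V_x$ stable under $K_x$ and $\theta$. Let $\chi_W$ be its character on $K_x\theta$, extended by zero, and put
$$\operatorname{Ind}W(\gamma)=\sum_{k\in K/K_x}\chi_W(k^{-1}\gamma k)\qquad(\gamma\in K\theta).$$

The functions $\chi_W$ are bounded uniformly in $x$ and $W$. Indeed, let $G^0$ be the subgroup generated by the parahoric subgroups. Conjugation by $G^0$ moves $x$ into a fixed closed alcove, and $K_x\theta$ into the stabilizer in $G^0\theta$ of one of its facets. These finitely many stabilizers are compact. So the dimension of $V_x$ and the eigenvalues of $K_x\theta$ on it are bounded.

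The root hyperplanes through $o$ divide $\mathcal C^\theta$ into finitely many relatively open simplicial cones
$$\{o+x_1\lambda_1+\dots+x_m\lambda_m:\ x_i>0\}.$$
We take the $\lambda_i$ to be $\theta$-fixed vectors in the coroot lattice. They are orbit sums of generators of a face of a Weyl chamber. A root which is positive on one $\lambda_i$ is nonnegative on all of them. A *cell* is a nonempty intersection of one of these cones with a facet.

Let $x$ lie in such a cone. Let $\bar N_i$ be the unipotent group whose roots are negative on $\lambda_i$, and put $Z_{i,x}=\bar N_i\cap G_{x,r}$. The images of these groups in the abelian group $G_{x,r}/G_{x,r+}$ are stable under $\theta$ and $K_x$. To see this, note that a root subgroup of $K_x$ which is positive on $\lambda_i$ lies in $G_{x,0+}$, while the others normalize $Z_{i,x}$. Put
$$W_x=\prod_{i=1}^m\bigl(1-\pi(e_{Z_{i,x}})\bigr)V_x.$$
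This space and the group $K_x$ depend only on the cell $c$ of $x$. We also write $W_c$.

**II.1. Lemma.** *For $\gamma\in K\theta$ we have*
$$\operatorname{tr}(\gamma\mid V_\Sigma)=\sum_{c\subset\Sigma}(-1)^{\dim c}\operatorname{Ind}W_c(\gamma).$$

*Proof.* We use the Euler integral $\int\cdot\,d\chi$. It gives mass $(-1)^k$ to a relatively open convex polytope of dimension $k$, and satisfies Fubini's theorem [Sc].

Compute the trace on the resolution, grouping the facets into $K$-orbits. The orbit of a facet $\tau\subset\mathcal C$ contributes only if $\theta\tau=\tau$. Its sign, including the effect of $\theta$ on the orientation, is then $(-1)^{\dim\tau^\theta}$. Hence
$$\operatorname{tr}(\gamma\mid V_\Sigma)=\int_{\mathcal C^\theta}1_\Sigma(x)\operatorname{Ind}V_x(\gamma)\,d\chi(x).$$

Fix one cone. For $I\subset\{1,\dots,m\}$, let $V_{x,I}$ be the subspace of $V_x$ fixed by all $Z_{i,x}$ with $i\in I$. Then $\chi_{W_x}=\sum_I(-1)^{|I|}\chi_{V_{x,I}}$. It suffices to show that, for $I\ne\emptyset$, the function $1_\Sigma(x)\operatorname{Ind}V_{x,I}(\gamma)$ has integral zero over the cone.

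Take $i\in I$, and replace $x$ by $x'=x-\varepsilon\lambda_i$ with $\varepsilon>0$ small. Only the roots $\pm\beta$ with $\beta(\lambda_i)>0$ are affected. For these roots the conditions on the valuation $k$ of the root coordinate are as follows.

| Group | Root $\beta$ | Root $-\beta$ |
|---|---|---|
| $K_x$ | $k+\beta(o)\ge0$ | $k-\beta(x)\ge0$ |
| $G_{x,r+}\prod_{j\in I}Z_{j,x}$ | $k+\beta(x)>r$ | $k-\beta(x)\ge r$ |

None of these conditions on the integer $k$ changes when $\beta(x)$ decreases slightly. So $K_{x'}=K_x$ and $V_{x',I}=V_{x,I}$.

Also $1_\Sigma(x')=1_\Sigma(x)$. Indeed, $\Sigma$ is a closed convex subcomplex containing $o$, and each $\alpha(x')$ lies between $\alpha(o)$ and $\alpha(x)$.

On each line in the direction $\lambda_i$, our function is therefore a finite combination of characteristic functions of intervals $(a,b]$. These have Euler integral zero. ∎

**II.2. Lemma.** *The norm of $\operatorname{Ind}W_x$ in $L^1(K\theta)$ is at most $C(1+|x-o|)^{1-d}$.*

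*Proof.* The norm is at most $\sup|\chi_{W_x}|$, so we may assume that $x$ is far from $o$. Let $x_i$ be its largest coordinate, and put $\lambda=\lambda_i$. Let $N,M,\bar N$ be defined by $\lambda$. Let $h$ be the largest value of a root on $\lambda$. Put
$$s=\left\lfloor\frac{x_i-r-1}{2h^2}\right\rfloor,\qquad y_a=x-as\lambda\quad(0\le a\le h),\qquad y=y_h.$$
Thus $s$ is comparable to $|x-o|$. Write $\bar N_z=\bar N\cap G_z$, $N_o=N\cap K$ and $M'=M\cap K_x$. We have Iwahori factorizations
$$K_x=N_o\bar N_xM',\qquad K_y=N_o\bar N_yM'=\bar N_yK_x.$$

The group $H=K\cap G_{y,x_i-hs}$ is normal in $K_y$ and contains $N_o$. It lies in $G_{x,r+}$, since $x_i-hs-h^2s>r$. So $\chi_{W_x}$ is invariant under translation by $H$.

Let $\bar N^a\subset\bar N$ be generated by the roots of $\lambda$-weight at most $-a$. The quotient $\bar N^a/\bar N^{a+1}$ is an $F$-vector space. Let $\Lambda_a$ be the image in it of $\bar N^a\cap\bar N_{y_a}$. The image of $\bar N^a\cap\bar N_{y_{a-1}}$ is $t^{as}\Lambda_a$.

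For $g\in M'$, conjugation by $g\theta$ is an automorphism $\Phi$ of $\bar N$. It acts $\sigma$-semilinearly on each $\Lambda_a$. Call $g$ *good* if
$$(1-\Phi)\Lambda_a\supset t^s\Lambda_a\qquad(1\le a\le h).$$
Replacing $g$ by $\lambda(u)g$ multiplies $\Phi$ by $u^{-a}$ on $\Lambda_a$. By Proposition 2(b), the elements which are not good have measure $O(s^{1-d})$ in $M'$.

Let $\psi$ be the function on $K_y\theta$ induced from $\chi_{W_x}$. We claim that $\psi(n\bar n_0g\theta)=0$ for $n\in N_o$, $\bar n_0\in\bar N_x$ and good $g$. By the invariance under $H$, this value is a multiple of
$$\int_{\bar N_y}\chi_{W_x}\bigl(\bar n^{-1}\bar n_0\Phi(\bar n)\,g\theta\bigr)\,d\bar n.\tag{2}$$

Consider the action $z\mapsto\bar n^{-1}z\Phi(\bar n)$ of $\bar N_y$ on itself. Since $g$ is good, any element of $\bar N^a\cap\bar N_{y_{a-1}}$ can be moved into $\bar N^{a+1}\cap\bar N_{y_a}$. Doing this for $a=1,\dots,h$ shows that all of $\bar N_x$ lies in the orbit of $1$.

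The action preserves Haar measure, and this orbit has positive measure. Its invariant measure is thus a multiple of the restriction of Haar measure. Therefore (2) is a multiple of $\int_{\bar N_x}\chi_{W_x}(z\,g\theta)\,dz$. This vanishes, because $W_x$ has no nonzero vector fixed by $Z_{i,x}\subset\bar N_x$. The claim is proved.

The support $S$ of $\psi$ is invariant under conjugation by $K_y$. So $\psi$ is also induced from $1_S\chi_{W_x}$, and by induction in stages so is $\operatorname{Ind}W_x$. Its $L^1$-norm is at most the mean of $|1_S\chi_{W_x}|$ over $K_x\theta$. By the claim this is $O(s^{1-d})$. ∎

*Proof of Theorem II.* There are $O(j^{\ell-1})$ cells at distance between $j$ and $j+1$ from $o$. By Lemma II.2,
$$\sum_c\|\operatorname{Ind}W_c\|_1\le C\sum_{j\ge1}j^{\ell-d}<\infty.$$
By Lemma II.1 the limit (1) exists in $L^1(K\theta)$. ∎

## Integrability for GL(n)

Let $G=\mathrm{GL}(n,F)$, $K=\mathrm{GL}(n,R)$ and $\theta=\sigma$. We identify $G\sigma$ with $G$.

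**III. Theorem.** *(a) If $d\ge2$, every twisted character $\chi_\pi$ is locally integrable.*

*(b) If $d=1$, every $\chi_\pi$ is a Radon measure. If moreover $n\ge2$ and $\pi|_G$ is irreducible and tempered, this measure is not absolutely continuous.*

By Theorem II we may assume that $d<\infty$. Put $G_m=\mathrm{GL}(n,E_m)$. For $g\in G_m$, the matrix
$$\mathcal N_mg=g\,\sigma(g)\cdots\sigma^{p^m-1}(g)$$
has its characteristic polynomial in $E[X]$. We regard class functions on the regular set of $\mathrm{GL}(n,E)$ as functions of the characteristic polynomial.

For $g_m\in G_m$ and $g\in G$, write $g_m\to g$ if the normalized valuations of the entries of $g_m-g^{(m)}$ tend to infinity. We use this notation along subsequences too. By fact 2, such limits respect products, inverses and $\sigma$.

A function $f\in C_c^\infty(G)$ is a combination of characteristic functions of small balls $g+t^jM_n(R)$. Replacing these by $g^{(m)}+M_n(\mathfrak p_m^j)$ defines $f_m\in C_c^\infty(G_m)$ for large $m$. We give the groups of integral points volume one. A convolution or a constant term of given functions involves only a fixed quotient $R/t^j$. So these operations commute with $f\mapsto f_m$ for large $m$.

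The first lemma combines known results on base change and on close fields.

**III.1. Lemma.** *There is a finite linear combination $\Theta$ of irreducible characters of $\mathrm{GL}(n,E)$ such that, for each $f$ and all large $m$,*
$$\chi_\pi(f)=\int_{G_m}f_m(g)\,\Theta(\mathcal N_mg)\,dg.\tag{3}$$
*If $\pi|_G$ is irreducible and tempered, $\Theta$ can be taken to be a nonzero multiple of an irreducible tempered character. For $\pi=I_P(1)$ one can take the character $\xi_P$ of the representation $I_P(1)$ of $\mathrm{GL}(n,E)$.*

*Proof.* We use the following results.

* For fixed $r$ and large $m$, the Hecke algebras of $G$ and $G_m$ for the principal congruence subgroups of level $r$ are isomorphic. The isomorphism matches double cosets through the Cartan decomposition (Kazhdan [K]).
* For large $m$, irreducible representations matched in this way have Langlands parameters which correspond under Deligne's isomorphism [D] of truncated Weil groups [ABPS].
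* Each $\sigma$-invariant irreducible tempered representation of $G_m$ is the base change of a tempered representation $\pi_0$ of $\mathrm{GL}(n,E)$. With the Whittaker normalization, the twisted character of the base change of $\pi_0$ is $\Theta_{\pi_0}\circ\mathcal N_m$. Identities of this form are preserved by parabolic induction ([AC], Ch. 1, §6; [C′]).
* Base change corresponds to restriction of parameters [He].

First let $\pi$ be irreducible and tempered. Scale $\pi(\sigma)$ so that it fixes the new vector [JPS], and take $r$ larger than the conductor. On each $f$, Kazhdan's isomorphism agrees with $f\mapsto f_m$ for large $m$. The Hecke algebra is finitely generated, so for large $m$ the isomorphism commutes with $\sigma$. We obtain $\sigma$-invariant representations $\pi_m$, and operators $\pi_m(\sigma)$, with $\chi_{\pi_m}(f_m)=\chi_\pi(f)$. Enlarging $r$, we get this for each $f$ and all large $m$.

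Let $\varphi$ be the parameter of $\pi$. Choose a finite Galois extension $L/E$ such that $\varphi$ is trivial on the inertia group $I_{F_L}$. For large $m$, the inclusion of Weil groups given by fact 3 induces an isomorphism
$$W_F/I_{F_L}\simeq W_{E_m}/I_{LE_m}.$$
Fact 2 for $LE_\infty$ identifies arbitrarily long truncations of $F_L/F$ and of $LE_m/E_m$, compatibly with their Galois groups. So for large $m$ the displayed isomorphism is Deligne's (compare [Ke]). The parameter of $\pi_m$ is thus the extension of $\varphi$ which is trivial on $I_{LE_m}$.

Consequently the $\pi_m$ are tempered, and each is the base change of the preceding one. They are therefore all base changes of a single tempered $\pi_0$.

The operator $\pi_m(\sigma)$ fixes the new vector, and so does the Whittaker normalized operator. Indeed, the Whittaker function $W$ of the new vector is nonzero at a diagonal matrix $a$ with last entry $1$. Since $a^{-1}\sigma(a)\in\mathrm{GL}(n-1,R_m)$, we have $W(\sigma a)=W(a)$. This proves (3) with $\Theta=\Theta_{\pi_0}$.

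Formula (3) is clear for the trivial representation, and it is preserved by unramified twists. It is also preserved by parabolic induction, since the twisted trace of an induced representation is computed from the constant term of $f$. So it holds for $I_P(1)$ and for $\sigma$-invariant standard modules.

Finally, the standard module of a $\sigma$-invariant irreducible representation is $\sigma$-invariant, and its other constituents have smaller Langlands exponents. Induction on the exponents, among the finitely many representations with a given cuspidal support, proves (3) in general. ∎

**III.2. Lemma.** *On the regular elements of $\mathrm{GL}(n,E)$ whose eigenvalues and their inverses are bounded by a given constant, we have $|\Theta|\le C\sum_P\xi_P$. The sum is over the standard parabolic subgroups.*

*Proof.* By compactness it suffices to treat elements $\gamma=s\exp Y$, where $s$ is a fixed semisimple element and $Y$ is near $0$ in the Lie algebra $\mathfrak h$ of its centralizer. There $\Theta$ is a combination of Fourier transforms of nilpotent orbital integrals of $\mathfrak h$ [H].

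The algebra $\mathfrak h$ is a product of general linear Lie algebras. By Howe [Ho], each of these Fourier transforms is a multiple of
$$\sum_{\mathfrak q\ni Y}\bigl|\det(\operatorname{ad}Y\mid\mathfrak h/\mathfrak q)\bigr|^{-1},$$
where $\mathfrak q$ runs over a conjugacy class of parabolic subalgebras. The sum has at most $n!$ terms. On the other hand (see [C′]),
$$\xi_P(\gamma)=\sum_{P'\ni\gamma}\delta_{P'}(\gamma)^{-1/2}\bigl|\det(1-\operatorname{Ad}\gamma\mid\mathfrak g/\mathfrak p')\bigr|^{-1},$$
where $P'$ runs over the conjugates of $P$.

A cocharacter defining $\mathfrak q$ also defines a parabolic subgroup $P'\ni\gamma$ with $\mathfrak p'\cap\mathfrak h=\mathfrak q$. Then $\mathfrak h/\mathfrak q\subset\mathfrak g/\mathfrak p'$, and the eigenvalues of $\operatorname{Ad}\gamma$ are bounded. So the term of $\mathfrak q$ is at most a constant times the term of $P'$. ∎

Let $\Omega\subset K$ be the compact set of elements $kb\,\sigma(k)^{-1}$, where $k\in K$, and $b\in K$ is upper triangular with diagonal entries in $\ker\mathcal N$.

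**III.3. Lemma.** *If $g_m\to g\in\Omega$, then the characteristic polynomial of $\mathcal N_mg_m$ tends to $(X-1)^n$.*

*Proof.* Expand $\operatorname{tr}\mathcal N_mg_m$ as a sum over cyclic sequences of indices $(i_0,\dots,i_{p^m-1})$. Shifting a sequence applies $\sigma$ to its term. An orbit of sequences of exact period $p^a$ therefore contributes
$$\operatorname{Tr}_{E_a/E}\prod_{0\le j<p^a}\sigma^j\bigl(N_{E_m/E_a}\,(g_m)_{i_ji_{j+1}}\bigr).$$
The ideals $\operatorname{Tr}_{E_a/E}R_a$ shrink to $0$ as $a\to\infty$ ([T], §3.1). So the contribution of the large periods is small, uniformly in $m$.

For fixed $a$, the norms of the entries converge in $E_a$ to the entries of $g^{(a)}$. For a zero entry this is clear. For the others it follows from the estimate of norms by the Herbrand function used in Proposition 1, applied to $E_\infty/E_a$.

Thus $\operatorname{tr}\mathcal N_mg_m$ has a limit which depends only on $g$. Using exterior powers, the same holds for the characteristic polynomial. For the sequence $k^{(m)}b^{(m)}\sigma(k^{(m)})^{-1}$ this polynomial is $(X-1)^n$. ∎

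*Proof of Theorem III.* Let $f$ be supported in a fixed compact set. On the support of $f_m$, the entries of $g^{\pm1}$ have $E_m$-valuation at least $-c$, with $c$ independent of $f$ and of the large integer $m$. The eigenvalues of $(\mathcal N_mg)^{\pm1}$ then have $E$-valuation at least $-c$. Lemmas III.1 and III.2 give, for large $m$,
$$|\chi_\pi(f)|\le C\sum_P\int_{G_m}|f_m(g)|\,\xi_P(\mathcal N_mg)\,dg=C\sum_P\mu_P(|f|).$$
So $\chi_\pi$ is a Radon measure, absolutely continuous with respect to $\sum_P\mu_P$. By Theorem I(a), this proves (a).

Now let $d=1$ and $n\ge2$, and let $\pi$ be irreducible and tempered. Near the identity we have $\Theta=\sum_Pc_P\xi_P$ [Ho]. Here $c_B\ne0$, because tempered representations of $\mathrm{GL}(n,E)$ are generic [R].

By Lemma III.3 and compactness, $\Omega$ has a compact open neighbourhood with the following property. If $f$ is supported in it and $m$ is large, then $\mathcal N_m$ maps the support of $f_m$ into the range of validity of this expansion. By (3),
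$$\chi_\pi=\sum_Pc_P\mu_P\qquad\text{near }\Omega.$$

The proof of Theorem I(b) shows that $\Omega$ has Haar measure zero, for every $n\ge2$. Since $\ker\mathcal N$ is open, $\mu_B(\Omega)>0$.

An element $g\in K$ lies in $\Omega$ exactly when all composition factors of the semilinear operator $g\sigma$ on $F^n$ are lines with eigenvalue in $\ker\mathcal N$. So the diagonal blocks of an element of $P\cap\Omega$ lie in the corresponding sets $\Omega$. If $P\ne B$, one block has size at least two, and therefore $\mu_P(\Omega)=0$.

Hence $\chi_\pi(\Omega)=c_B\,\mu_B(\Omega)\ne0$, although $\Omega$ has Haar measure zero. ∎
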